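\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Families of cuspforms over CM fields]{Iwasawa theory for $p$-adic families of elliptic modular cuspforms over CM fields}
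\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ochiai proved that the second Iwasawa cohomology over $\Q$ of a Coleman family with large Galois image is torsion, and bounded it by the Beilinson--Kato Euler system. We prove the torsion property over every totally real or CM field, for every family without complex multiplication. It follows from the vanishing of Bloch--Kato Selmer groups at non-central critical twists over such fields, which we prove by congruences on definite unitary groups, without an Euler system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. The main theorem of Ochiai \cite{Oc} concerns a Coleman family whose Galois image contains $SL_2$ of the coefficient ring and whose residual representation is irreducible at $p$. It asserts that the two-variable Iwasawa cohomology $H^2$ over $\Q$ is torsion, and it bounds the characteristic ideal by a Beilinson--Kato element. In this article we extend the first assertion from $\Q$ to an arbitrary totally real or CM field, and we replace the two hypotheses by the absence of complex multiplication (Theorem 3). The difficulty is already present for a single cuspform, so we begin there.

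In the three theorems below, $L$ is any totally real or CM number field, and $\Sigma$ is a finite set of places containing those above $p$, $\infty$ and the level. As in \cite{Oc}, $\Lambda^\sharp_\cyc$ is the algebra $\Lambda_\cyc=\Z_p[[\mathrm{Gal}(\Q(\mu_{p^\infty})/\Q)]]$ with its tautological Galois action, and $\Sel$ is Greenberg's Selmer group. We put
\[
\mathbf H^i(L,T)=H^i\bigl(L_\Sigma/L,(T\widehat\otimes_{\Z_p}\Lambda^\sharp_\cyc)^*(1)\bigr).
\]

\begin{mainthm}
Let $f$ be an elliptic newform of weight $k\geq3$ without complex multiplication, $T\subset V_f$ a Galois stable lattice and $A=V_f/T$.
\begin{enumerate}
\item $H^1_f(L,V_f(j))=0$ for all $j$ with $1\leq j\leq k-1$ and $j\neq k/2$.
\item $\mathbf H^2(L,T)$ is a torsion $\Lambda_\cyc$-module.
\item If $f$ is ordinary at $p$, then $\Sel_A(L(\mu_{p^\infty}))^\vee$ is torsion over the Iwasawa algebra $\Lambda_L$ of $L(\mu_{p^\infty})/L$.
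\end{enumerate}
\end{mainthm}

When $L/\Q$ is abelian, this is due to Kato \cite[Theorems 12.4, 14.2, 17.4]{Ka}. Other Euler systems give results of this kind, under additional hypotheses, for twists by odd two-dimensional Artin representations \cite{KLZ} and for Hilbert modular forms over real quadratic fields \cite{LZ}. Over a general totally real field, the methods of Kolyvagin and Bertolini--Darmon apply to the central twist (see \cite{Ne}). They require a non-vanishing central value or derivative over $L$, which is not known to occur in a given family of elliptic cuspforms.

For ordinary families, we obtain the following extension of \cite[Theorem 2 (2)]{Oc}.

\begin{mainthm}
Let $\mathbb F$ be a Hida family over $\mathbb I$ without complex multiplication, $\mathbb T$ a lattice in its Galois representation and $\mathbb A=\mathbb T\otimes_{\mathbb I}\mathbb I^\vee$.
\begin{enumerate}
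\item $\Sel_{\mathbb A}(L(\mu_{p^\infty}))^\vee$ is a torsion $\mathbb I\widehat\otimes\Lambda_L$-module.
\item The conclusion of Theorem 1 (3) holds for all but finitely many arithmetic specializations of $\mathbb F$, those of weight two included.
\end{enumerate}
\end{mainthm}

The extension of Ochiai's theorem is as follows.

\begin{mainthm}
Let $\mathbb F$ be a Coleman family of any slope over $\mathbb I=\Lambda_{(k_0;r),\OO}$, without complex multiplication, and let $\mathbb T\cong\mathbb I^{\oplus2}$ be its Galois representation.
\begin{enumerate}
\item Over every local component of $\mathbb I\widehat\otimes\Lambda_\cyc$, the module $\mathbf H^2(L,\mathbb T)$ is torsion and $\mathbf H^1(L,\mathbb T)$ has rank $[L:\Q]$.
\item For all but finitely many points $z$ of the disc, classical or not, $\mathbf H^2(L,\mathbb T_z)$ is a torsion $\Lambda_\cyc$-module.
\end{enumerate}
\end{mainthm}

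Since \cite{Oc}, zeta elements have been constructed over universal deformation spaces \cite{Na,CW}, and the Main Conjecture over $\Q$ has been proved in many non-ordinary cases \cite{FW,CLW}. These works rest on Kato's classes, which exist over abelian fields only. We do not extend the inclusion of characteristic ideals in \cite{Oc} to $L$, because we have no zeta element there. Nor do we treat a prescribed form of weight two, or number fields not contained in a CM field.

The idea of the proof is the following. For $j<k/2$ and $m=k-2j$, the representation $V_f(j)\oplus\Q_p\oplus\dots\oplus\Q_p(1-m)$ comes, after base change, from an automorphic representation $\pi$ of a definite unitary group. We add to the level $r$ primes whose Frobenius elements act on $V_f(j)$ at distance $p^{-n}$ from the identity. The congruences between $\pi$ and other forms are measured by the norm of the projector onto a stabilization of $\pi$. A version of Ihara's lemma shows that this norm is $\gg p^{4rn}$. On the other hand, the same primes allow a tamely ramified deformation of $\pi$ in two variables, and Ribet's method bounds the norm by the leading term of a Fitting ideal. A non-zero Selmer group makes this bound $\ll p^{(4r-2)n}$, a contradiction.

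Several ingredients are borrowed. The form of Ribet's method is that of Bella\"iche--Chenevier \cite{BC}, and level raising for endoscopic forms on $U(3)$ goes back to Bella\"iche's thesis and \cite{BG}. The choice of primes follows the pattern of \cite{MR}, and the use of second order terms is modelled on the derived heights of \cite{BD}. Limits of auxiliary levels along an ultrafilter were introduced by Scholze and are used in \cite{Pa,NT,Sw}. Sweeting has also used periods to force level raising. The closest result is the vanishing of adjoint Selmer groups by Newton--Thorne \cite{NT}, which requires an irreducible representation. Ours is an analogue for an off-diagonal part of the adjoint of a reducible one.

\section{Selmer groups of a Hilbert modular cuspform}

Let $E/\Q_p$ be a finite extension with ring of integers $\OO$. We shall enlarge it finitely many times. The representation $E(1)$ has Hodge--Tate weight $1$ and is pure of weight $-2$, and $V_f$ is pure of weight $k-1$. Sections 2--6 prove the following theorem.

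\begin{thm}\label{thm:BK}
Let $F$ be a totally real field and $m\geq1$. Let $\mathbf f$ be a cuspidal Hilbert newform over $F$ without complex multiplication, whose weights satisfy $k_\tau\equiv m\bmod2$ and $k_\tau\geq m+2$. Let $V$ be the Tate twist of its $p$-adic representation which is pure of weight $m-1$. Then $H^1_f(F,V)=H^1_f(F,V^*(1))=0$.
\end{thm}

\subsection{Review of known facts}
The Hodge--Tate weights of $V$ at $\tau$ are $(k_\tau-m)/2\geq1$ and $(2-m-k_\tau)/2\leq-m$. The Zariski closure of the image of any open subgroup of $G_F$ contains $SL_2$. We also use the following facts.

\begin{enumerate}
\item[(a)] The Weil--Deligne representations of $V$ are pure \cite{Ca}. As $V^*(1)$ has weight $\leq-2$, it has no invariants over any non-archimedean local field, and $D_{\mathrm{cris}}(V^*(1))^{\varphi=1}=0$. Hence, for $V$, we have $H^1_f=H^1$ at finite places prime to $p$, and $H^1_f=H^1_g$ above $p$ \cite{BK}.
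\item[(b)] $\dim H^1_f(F,V)=\dim H^1_f(F,V^*(1))$. Indeed, by Poitou--Tate duality the difference is $\sum_{u\mid p}\dim D_{\mathrm{dR},u}(V)/\mathrm{Fil}^0-\sum_{u\mid\infty}\dim H^0(F_u,V)$, and both sums equal $[F:\Q]$.
\item[(c)] For $i\geq1$, an extension of $E$ by $E(-i)$ over a number field which is finitely ramified and de Rham above $p$ splits. Indeed it splits locally everywhere, and the group of such classes is dual to a subgroup of $H^2(E(i+1))$, which vanishes by Soul\'e \cite{So}.
\end{enumerate}

Let $k$ be a $p$-adic field. Fix a finite Galois extension of $\Q_p$ containing $k$ and an integer $w$. Let $\mathcal C$ be the class of representations of $G_k$ which become semistable over this extension, with Hodge--Tate weights in $[-w,w]$. Let $\mathfrak j\subset\OO[[G_k]]$ be the intersection of their annihilators.

\begin{lemma}\label{lem:liu}
A continuous finite-dimensional representation killed by $\mathfrak j$ is de Rham.
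\end{lemma}

\begin{proof}
Let $T$ be a stable lattice. By compactness, the action on $T/p^i$ factors through the image of $\OO[[G_k]]$ in the endomorphism ring of one member of $\mathcal C$. So $T/p^i$ is a quotient of a lattice in a member of $\mathcal C$, for every $i$. Liu's theorem \cite{Li} says that $T[1/p]$ then belongs to $\mathcal C$.
\end{proof}

\subsection{Reduction by base change}
Selmer groups inject under finite extension of the base field. Choose a CM quadratic extension $K/F$, with character $\epsilon$. After a solvable totally real base change, we may assume that
\begin{itemize}
\item $\det V=\epsilon^m\chi_\cyc^{1-m}$, and $F\neq\Q$;
\item $K/F$ is unramified at all finite places, and it is split above $p$ and wherever $V$ ramifies.
\end{itemize}
One more quadratic base change is made in Proposition \ref{prop:mult}. Fix a complex conjugation $c\in G_F$. It decomposes
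\[
H=H^1_f(K,V)=H_+\oplus H_-,\qquad H^*=H^1_f(K,V^*(1))=H^*_+\oplus H^*_-.
\]
By (b), applied to $V$ and $V\otimes\epsilon$, we have $\dim H_\pm=\dim H^*_\pm=:s_\pm$. Put
\[
s=\max(s_+,s_-),\qquad r=s+1.
\]
We have to show that $s=0$.

\section{Setting of automorphic forms on a definite unitary group}

\subsection{Review of the endoscopic classification}
Put $d=m+2$ and $[m]=E\oplus E(-1)\oplus\dots\oplus E(1-m)$. Let $G/F$ be the unitary group of the form $\sum x_i\bar x_i$ on $K^d$. A split place of $F$ is always given with a place $v$ of $K$ above it, so that the local group is $GL_d(K_v)$. Let $\mathcal W$ be the algebraic representation with infinitesimal character
\[
\Bigl(\tfrac{k_\tau-1}2,\tfrac{m-1}2,\tfrac{m-3}2,\dots,\tfrac{1-m}2,\tfrac{1-k_\tau}2\Bigr)_\tau .
\]
It is self-dual. For an open subgroup $U\subset G(\widehat\OO_F)$, let $\cS(U)$ be the space of functions $\phi:G(F)\backslash G(\mathbf A_F^\infty)\to\mathcal W$ with $\phi(gu)=u_p^{-1}\phi(g)$ for $u\in U$. It carries the supremum norm for a fixed stable lattice of $\mathcal W$, and the pairing $\langle\ ,\ \rangle$ given by summation over double cosets. A fixed element of $G(\mathbf A_F^\infty)$ acts with norm bounded independently of $U$. All automorphic representations of $G$ below have weight $\mathcal W$ and are spherical at the inert places.

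\begin{prop}[\cite{La,BLGGT,Ca,BR}]\label{prop:galois}
To each automorphic representation $\pi'$ is attached a semisimple representation $\rho_{\pi'}$ of $G_K$, with $\rho_{\pi'}^c\cong\rho_{\pi'}^*(1-m)$, which has the following properties.
\begin{enumerate}
\item It is unramified at the inert places and de Rham above $p$, with the Hodge--Tate weights of $V\oplus[m]$. At a split place $v$ it corresponds to $\pi'_v\otimes|\det|^{(1-m)/2}$ under the local Langlands correspondence.
\item $\rho_{\pi'}=\bigoplus_i\rho_i\otimes[m_i]$, where $\rho_i$ is pure of weight $m-m_i$ and is attached to a cuspidal representation of $GL_{d_i}(\mathbf A_K)$. If $d_i\leq3$, then $\rho_i$ is irreducible.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:mult}
After a totally real quadratic base change, the following holds. Let $\chi=\psi/\psi^c$, where $\psi$ is a finite order character of $G_K$ unramified at the inert places. Then there is exactly one $\pi(\chi)$ with $\rho_{\pi(\chi)}=V\oplus\chi\otimes[m]$, and it has multiplicity one. At a split place $v$, it is induced from $\pi_{\mathbf f,v}\otimes(\chi_v\circ\det_m)$.
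\end{prop}

\begin{proof}
We apply the multiplicity formula (\cite{Ro} for $m=1$, \cite{Mo,CZ} in general) to the parameter $\mathbf f_K\boxplus\chi[m]$. Our condition on $\det V$ gives this parameter the required conjugate self-duality. The local components are prescribed, and the multiplicity is $1$ or $0$ according as a product of local signs is $+1$ or $-1$. For even $m$, this product includes the local root numbers of $\mathbf f_K\otimes\chi^{-1}$. The split places contribute $+1$, and $\chi$ is trivial at all other places. So the product is independent of $\chi$. Take a quadratic extension which is split at infinity and at the finitely many places where the data normalizing the signs are ramified. Over it, every non-trivial sign occurs twice.
\end{proof}

\begin{rem}\label{rem:arthur}
For $m\geq2$, we use \cite{Mo,CZ} as stated there, including their reliance on the stabilization of the twisted trace formula. Theorems 2 and 3, and Theorem 1 (2), (3) for odd $k$, need only Rogawski's case $m=1$.
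\end{rem}

Put $\pi=\pi(1)$. It is self-dual and has trivial central character. Fix a finite set $S$ of split places, containing those above $p$ and those where $V$ ramifies, such that the primes above $S$ generate the class group of $K$. Fix a level $U$, maximal outside $S$, such that $\pi^U\neq0$ and $G(F)$ meets every conjugate of $U$ trivially. Choose $\theta_0,\theta_0^*\in\pi^U$ with $\langle\theta_0,\theta_0^*\rangle=1$. Choose a Hecke operator $e_S$ at $S$ which acts on $\pi^U$ as $\langle\,\cdot\,,\theta_0^*\rangle\theta_0$.

Only finitely many inertial types occur at $u\in S$ in level $U_u$. For the places $u\mid p$ of $K$, we define ideals $\mathfrak j_u$ as in Lemma \ref{lem:liu}, using the same data for all $u$. We take these data so large that $\mathfrak j_u$ kills every $\rho_{\pi'}$ whose level at $S$ is that of $U$, and every extension defined by a class in $H$.

\subsection{Hecke operators at an auxiliary prime}\label{ss:hecke}
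Let $v\notin S$ be split, with uniformizer $\varpi$ and residue field $\mathbb F_q$. Let $P_v$ be the stabilizer of the two lattices
\[
L_0=\OO_v^d\supset L_1=\OO_v^2\oplus\varpi\OO_v^m .
\]
The determinant on $L_0/L_1$ is a homomorphism $P_v\to\mathbb F_q^\times$, with kernel $P_v^1$. Let $\mathcal H_v$ be the commutative $\OO$-algebra generated by the double cosets modulo $P^1_v$ of
\[
\diag(\varpi^{-1}1_i,1_{d-i})\quad(i=1,2),\qquad\diag(1_{d-i},\varpi1_i)\quad(1\leq i\leq m).
\]
Call the first two $A_1$ and $A_2$.

Let $\delta$ be a character of $\mathbb F_q^\times$. The $\delta$-eigenspace of $P_v$ in $\pi'_v$ maps isomorphically onto the corresponding space in the Jacquet module for $GL_2\times GL_m$, compatibly with these operators \cite{BuK}. Thus an eigensystem of $\mathcal H_v$ on it is given by an ordering $\beta_1,\dots,\beta_d$ of the eigenvalues on $\rho_{\pi'}$ of a geometric Frobenius corresponding to $\varpi$. Up to integral powers of $q$, the generators act by the elementary symmetric functions of $\beta_1^{-1},\beta_2^{-1}$ and of $\beta_3,\dots,\beta_d$. Let $\mathcal N_v\in\mathcal H_v$ correspond to
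\[
\prod_{i\leq2<j}\ \prod_{a=-1}^{1}(q^a-\beta_j/\beta_i)^{d^2}.
\]

\begin{lemma}\label{lem:local}
Suppose that $\pi'_v$ has a non-zero $\delta$-eigenvector, and view $\delta$ as a character of inertia.
\begin{enumerate}
\item An element $\sigma\in I_v$ acts on $\rho_{\pi'}$ with eigenvalues $1,1,\delta(\sigma),\dots,\delta(\sigma)$, and $(\sigma-1)(\sigma-\delta(\sigma))=0$.
\item If $\delta=1$ and $\pi'_v$ is not spherical, then $\mathcal N_v$ kills $(\pi'_v)^{P_v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The eigenvalues are read off from the Jacquet module. The standard module of $\pi'_v$ is induced from twists of Steinberg representations $\mathrm{St}_a$. By the geometric lemma, it has a $\delta$-eigenvector only if each $\mathrm{St}_a$ can give at most one exponent to each factor of $GL_2\times GL_m$. Hence $a\leq2$, and $a=1$ if $\delta\neq1$. So the monodromy has square zero, and it vanishes if $\delta\neq1$.

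(2) Suppose that some eigensystem has $\beta_j/\beta_i\notin\{1,q^{\pm1}\}$ for $i\leq2<j$. By Zelevinsky's criterion, $\pi'_v$ is then irreducibly induced from some $\pi_1\otimes\pi_2$ with these exponents. The part of the Jacquet module with these exponents is $\pi_1\otimes\pi_2$ itself. So $\pi_1$, $\pi_2$ and $\pi'_v$ are spherical. Therefore, if $\pi'_v$ is not spherical, the product without the exponent $d^2$ is nilpotent on $(\pi'_v)^{P_v}$. This space has dimension at most $d^2$.
\end{proof}

\section{Auxiliary primes and a lower bound for congruences}

\subsection{Choice of the primes}
Let $G'\subset G$ be the unitary group of the first two coordinates.

\begin{lemma}\label{lem:period}
There are a split place $u_0\notin S$, a form $\phi\in\pi$ and an automorphic representation of $G'$ along which $\phi|_{G'}$ has a non-zero component, whose Galois representation $\varrho:G_K\to GL_2(E)$ has the following property. For every $g\in G_K$, there is $\nu\in I_{u_0}$ with $\det(1-\varrho(g\nu))\neq0$.
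\end{lemma}

\begin{proof}
Take $u_0$ with residue field $k\neq\mathbb F_2$, and a cuspidal representation $\Theta$ of $GL_2(k)$ with non-trivial central character. The representation $\pi_{u_0}$ contains the space of functions on flags (line $\subset$ plane) in $k^d$. The stabilizer in $GL_2(k)$ of the flag $\langle e_1+e_3\rangle\subset\langle e_1+e_3,e_2\rangle$ is $\diag(1,*)$, and this group has a fixed vector in $\Theta$. So $\pi$ contains a non-zero $\Theta$-isotypic form $\phi$. By weak approximation, we may translate $\phi$ away from $u_0$ so that $\phi(1)\neq0$.

Every component of $\phi|_{G'}$ is then supercuspidal of type $\Theta$ at $u_0$. Thus $I_{u_0}$ acts on $\varrho$ through a finite quotient, and it has no invariants in $\varrho$ or in $\det\varrho$. The average over $\nu$ of $\det(1-\varrho(g\nu))=1-\tr\varrho(g\nu)+\det\varrho(g\nu)$ is therefore $1$.
\end{proof}

Let $\Omega/K$ be the metabelian extension generated by all $p$-power roots of the $S$-units of $K$. The second derived subgroup of $G_K$ has Zariski dense image in $SL(V)$. For a generic element $\gamma_1$ of this subgroup close to $1$, the element $\gamma=\gamma_1c\gamma_1^{-1}c$ satisfies
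\[
c\gamma c=\gamma^{-1},\qquad\gamma|_V=\exp A,\qquad A^2=\kappa\in E^\times,\qquad\varrho(\gamma^{p^n})\to1 .
\]
Fix such a $\gamma$. Fix a basis $\zeta$ of $\Z_p(1)$, and use it to pair $V$ with $V^*(1)$.

\begin{lemma}\label{lem:tau}
There are commutators $\tau_1,\dots,\tau_s\in G_K$, acting trivially on $V$ and on $\Omega$, with the following property. Define a bilinear form $\mathsf B_t:H\times H^*\to E[t]$ on eigenvectors of $c$ by
\[
\mathsf B_t(a,a^*)=\begin{cases}-t\sum_j\langle a(\tau_j),a^*(\tau_j)\rangle&\text{if the signs of $a$ and $a^*$ agree,}\\ \sum_j\langle Aa(\tau_j),a^*(\tau_j)\rangle&\text{otherwise.}\end{cases}
\]
Then the coefficient of $t^{|s_+-s_-|}$ in $\det\mathsf B_t$ is non-zero.
\end{lemma}

\begin{proof}
Let $N\subset G_K$ be the kernel of $V\oplus E(1)$. The Lie algebra of $G_K/N$ is reductive, and its derived algebra has no invariants in $V$. So $H^1(G_K/N,-)$ vanishes for $V$ and for $V^*(1)$. These two representations are absolutely irreducible and non-isomorphic. Hence the image of the evaluation homomorphism
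\[
N\longrightarrow\Hom(H,V)\oplus\Hom(H^*,V^*(1))
\]
spans the target. Being a subgroup, it is Zariski dense. The commutators $[\gamma,\tau]$ with $\tau\in N$ also have Zariski dense image, since $\gamma-1$ is invertible, and they fix $\Omega$.

It thus suffices to find one point of the $s$-th power of the target at which the coefficient is non-zero. Choose $e\in V$ and $e^*\in V^*(1)$ with $\langle e,e^*\rangle\langle Ae,e^*\rangle\neq0$. In the $j$-th copy, send the $j$-th basis vectors of $H_\pm$ to $e$, those of $H^*_\pm$ to $e^*$, and the other basis vectors to $0$. Then $\mathsf B_t$ is block diagonal. It has $\min(s_+,s_-)$ blocks of size two, invertible at $t=0$, and $|s_+-s_-|$ blocks equal to $-t\langle e,e^*\rangle$.
\end{proof}

Put $\tau_0=1$. For $0\leq j\leq s$, choose $\nu_j\in I_{u_0}$ with $\det(1-\varrho(\tau_j\nu_j))\neq0$.

For each large integer $n$, we now choose successively primes $v_0,\dots,v_s$ of $K$, together with Frobenius elements $\Phi_j$, inertia elements $\sigma_j$ and characters $\ell_j:G_K\to\Z/p^{n^2}$. The $v_j$ have degree one and lie over distinct rational primes, outside the finite set of primes involved in our fixed choices. By the Chebotarev theorem, we may require that
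\begin{equation}\label{eq:frob}
\Phi_0\ \text{ agrees with }\ \gamma^{p^n}\nu_0,\qquad\Phi_j\ \text{ agrees with }\ \gamma^{p^n}\tau_j\nu_j\sigma_0\quad(j\geq1).
\end{equation}
Here agreement is required modulo $p^{n^2}$ on $V$, on $\varrho$ and on fixed cocycles representing bases of $H$ and $H^*$. It is also required on all $p^{n^2}$-th roots of $S$-units and, for $j\geq1$, under $\ell_0$.

Then $v_j$ has norm $\equiv1\bmod p^{n^2}$, and the $S$-units are $p^{n^2}$-th powers modulo $v_j$. Let $\sigma_j\in I_{v_j}$ map to $\zeta$ under the tame character. By class field theory, there is $\psi_j:G_K\to\Z/p^{n^2}$ which is ramified only at $v_j$, is trivial on the decomposition groups above $S$, and has $\psi_j(\sigma_j)=1$. We put $\ell_j=\psi_j-\psi_j^c$ and $\bar\sigma_j=c\sigma_jc$. Finally, put
\[
\Delta_n=(\Z/p^{n^2})^2,\qquad\chi_n=(\ell_0,\ \ell_1+\dots+\ell_s):G_K\longrightarrow\Delta_n .
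\]

Let $U_0(n)\subset U$ have component $P_{v_j}$ at each $v_j$. The restrictions of $\chi_n$ to the inertia groups define a homomorphism $U_0(n)\to\Delta_n$. Let $U_1(n)$ be its kernel. From now on we suppose that $s>0$, so that this homomorphism is surjective. We call a character $\delta$ of $\Delta_n$ \emph{generic} if $\delta\chi_n$ is ramified at every $v_j$. The representation $\pi(\delta\chi_n)$ has level $U_1(n)$, and it has the same components at $S$ as $\pi$.

\subsection{A version of Ihara's lemma}
In what follows, all bounds are uniform in $n$.

\begin{prop}\label{prop:ihara}
There are bounded $\Delta_n$-linear Hecke operators $T_n$ on $\cS(U_1(n))$ and bounded elements $\alpha_n\in E[\Delta_n]$, with augmentation $\alpha_n^0$, such that:
\begin{enumerate}
\item For generic $\delta$, the operator $e_S$ is a projector of rank one on $\pi(\delta\chi_n)^{U_1(n)}$, and $T_n$ acts there as $\delta(\alpha_n)e_S$.
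\item On $\cS(U_0(n))$ we have $T_n=\alpha^0_ne_n$, where $e_n$ is a projector of rank one and $\mathrm{ord}_p(\alpha_n^0)=O(n)$.
\item $\|e_n\|\gg p^{4rn}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be one of the $v_j$. Congruences below are modulo $p^{n^2}$ times bounded quantities, so that $q\equiv1$. Let $a_1,a_2$ be the eigenvalues of geometric Frobenius on $V$. By \eqref{eq:frob}, each of $a_1-1$, $a_2-1$ and $a_1-a_2$ has valuation $n+O(1)$.

By the geometric lemma, the eigensystems of $\mathcal H_v$ on $\pi_v^{P_v}$ are given by
\[
\{\beta_1,\beta_2\}=\{a_1,a_2\},\quad\{a_1,z\},\quad\{a_2,z\},\quad\{z,z'\},
\]
each with multiplicity one. Here $z$ is one end of the segment $1,q,\dots,q^{m-1}$ and $z'$ is its neighbour; the last pair is absent if $m=1$. The eigensystems are distinct. Let $\mathcal P_v\in\mathcal H_v$ correspond to $(1-z/\beta_1)(1-z/\beta_2)$. It acts as a scalar $b_v$ times the projector onto the first eigenspace, and
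\[
\mathrm{ord}_p(b_v)=2n+O(1),\qquad\mathcal P_v\equiv1-A_1+A_2 .
\]

Choose once and for all an unramified Hecke operator $T'$ which is $1$ on $\pi$ and $0$ on the other representations of level $U$. Put $T_n=T'e_S\prod_v\mathcal N_v\mathcal P_v$. For generic $\delta$, the relevant eigenspace of $P_v$ in $\pi(\delta\chi_n)_v$ is a line, on which $(\beta_i)=(a_1,a_2,\eta,q\eta,\dots,q^{m-1}\eta)$ with $\eta=\delta\chi_n(\varpi)$. This defines $\alpha_n$ and proves (1). Assertion (2) follows from Lemma \ref{lem:local} (2), Proposition \ref{prop:mult} and the valuations above.

For (3), we regard a form $\theta$ which is spherical at $v$ as a function of the lattice $gL_0$, and we write $\theta'$ for the form $g\mapsto\theta(gL_1)$. The operator $A_1$ sends $\theta$ to $q^m\sum\theta(gL)$, summed over $L_0\subsetneq L\subsetneq\varpi^{-1}L_1$. The operator $A_2$ sends it to $q^{2m}\theta(\varpi^{-1}gL_1)$. The transposes act on $\theta'$ by the dual formulas. The centre acts trivially on $\pi$, so for $\theta\in\pi$ we get
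\[
\mathcal P_v\theta\equiv{}^t\mathcal P_v\theta'\equiv\nabla_v\theta,\qquad(\nabla_v\theta)(g)=\theta(gL_0)+\theta(gL_1)-\sum_{\varpi L_0\subsetneq L\subsetneq L_1}\theta(gL).
\]
Put $\theta_n=\prod_v\mathcal P_v\,\theta_0$ and $\theta_n^*=\prod_v{}^t\mathcal P_v\,\theta_0^{*\prime}$, where the prime is applied at every $v$.

We claim that $\|\theta_n\|\gg1$. The form $\phi$ of Lemma \ref{lem:period} is obtained from $\theta_0$ by a fixed element of the group ring, supported at finitely many places. Hence $\|\prod\nabla_v\theta_0\|\gg\|\prod\nabla_v\phi\|$. On restriction to $G'$, the operator $\nabla_v$ becomes $S_v^{-1}(1-T_v+S_v)$, where $T_v$ and $S_v$ are the usual Hecke operators of $GL_2$. On the component given by Lemma \ref{lem:period}, its eigenvalue is congruent to a unit times $\det(1-\varrho(\Phi_j))$. This tends to $\det(1-\varrho(\tau_j\nu_j))\neq0$. Since $\phi|_{G'}$ lies in a fixed finite-dimensional space stable under these operators, the claim follows. In the same way $\|\theta^*_n\|\gg1$.

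Consequently $e_n=\langle\,\cdot\,,\theta_n^*\rangle\theta_n/\langle\theta_n,\theta_n^*\rangle$. We have $\langle\theta_n,\theta_n^*\rangle=\prod_vb_v\cdot\langle\theta_n,\theta_0^{*\prime}\rangle$. The last pairing is computed by summing $\theta_n$, at each $v$, over all $L_0$ with $L_1$ fixed. Let $\beta_1,\dots,\beta_d$ be the numbers $a_1,a_2,1,q,\dots,q^{m-1}$. The factor which results at $v$ is congruent to
\[
\sum_{i<j}\beta_i\beta_j+\binom d2-(d-1)\sum_i\beta_i=\sum_{i<j}(1-\beta_i)(1-\beta_j)\equiv(1-a_1)(1-a_2).
\]
So $\langle\theta_n,\theta_n^*\rangle$ has valuation $4rn+O(1)$, and (3) follows.
\end{proof}

\section{Selmer module for a tame deformation}

\subsection{Passage to the limit}
Fix a non-principal ultrafilter on the set of $n$. Limits, and the words ``almost all'', refer to it. Call a bounded sequence $(a_n)$ in $E$ \emph{negligible} if $\mathrm{ord}_p(a_n)/n\to\infty$. The bounded sequences modulo the negligible ones form a valuation ring $\VV\supset E$. Its residue field is $E$, and the residue map is the limit. The sequence $x=(p^n)$ is a non-zero element of its maximal ideal. Let $\mathfrak M$ be the maximal ideal of $\VV[[t,y]]$.

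Sending $(a,b)\in\Delta_n$ to $\exp(-at-by)$ defines a ring homomorphism
\begin{equation}\label{eq:taylor}
\prod_n\OO[\Delta_n]\longrightarrow\VV[[t,y]].
\end{equation}
Let $R\subset\VV[[t,y]]$ be the localization of its image at the prime below $\mathfrak M$. It is a local $\VV$-algebra with residue field $E$. It is stable under the involution $\iota:(t,y)\mapsto(-t,-y)$.

Fix a finite extension $K'/K$, Galois over $F$ and unramified outside $S$, which trivializes the reduction of a lattice in $V\oplus E(1)$. Let $\Gamma_n$ be the Galois group over $K$ of the maximal pro-$p$ extension of $K'$ unramified outside $S$ and the $v_j,\bar v_j$. By class field theory, $\Gamma_n$ has a bounded number of topological generators. Put $\bL=\prod_n\OO[[\Gamma_n]]$, and let $\mathbf I\subset\bL$ be the product of the augmentation ideals $I_n$. It is a finitely generated left ideal. We view $G_K$ and the $\mathfrak j_u$ in $\bL$ diagonally, and we view $\sigma_j,\bar\sigma_j,\Phi_j$ as sequences. With $\chi=(\chi_n)$, the ring $\bL$ acts on $\mathbf V=V\otimes_ER(\chi^{-1})$.

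\begin{defn}
A \emph{Selmer cocycle} with coefficients in an $R$-module $B$ is a $\bL$-linear map $b:\mathbf I\to\mathbf V\otimes_RB$ which kills $\gamma-1$ and the $\mathfrak j_u$. We write $b(g)$ for $b(g-1)$.
\end{defn}

There is a universal Selmer cocycle $\mathbf b$. Its coefficient module $\XX$ is a quotient of $\mathbf V^*\otimes_{\bL}\mathbf I$, so it is finitely generated over $R$. The rule $b\mapsto(g\mapsto c\,b(cgc))$ gives $\XX$ an $\iota$-semilinear involution, with eigenspaces $\XX_\pm$. Put $\mathcal H=\Hom_R(\XX,E)=\mathcal H_+\oplus\mathcal H_-$.

A class in $H$ has a unique cocycle vanishing at $\gamma$. This is a Selmer cocycle with coefficients in $\VV$, on which $R$ acts through $t=y=0$. By reduction we obtain $H_\pm\subset\mathcal H_\pm$.

\begin{lemma}\label{lem:limit}
Let $W$ be $V$, or $E(-i)$ with $i\geq1$. Let $b:\mathbf I\to W$ be a $\bL$-linear map which kills the $\mathfrak j_u$.
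\begin{enumerate}
\item If $b$ vanishes at all $\sigma_j$ and $\bar\sigma_j$, then $b$ comes from a continuous cocycle of $G_K$ which is unramified outside $S$ and de Rham above $p$.
\item If $b\in\mathcal H_\pm$ and $a^*\in H^*_\pm$ have the same sign, then $\sum_j\langle b(\sigma_j),a^*(\tau_j)\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\mathbf I$ is finitely generated, $b$ takes values in a stable lattice $W^\circ$. Fix $l\geq1$. For almost all $n$, the values of $b$ on the generators define a linear map $b_n:I_n\to W^\circ/p^l$. Otherwise, a sequence of violated relations would be a relation violated by $b$. So $b\bmod p^l$ is the limit of the continuous cocycles $b_n$.

A fixed local Galois group has only finitely many cocycles with values in $W^\circ/p^l$. Hence $b_n$ and $b$ have the same restriction modulo $p^l$ at each place above $S$, for almost all $n$. In particular the restrictions of $b$ are continuous, and they are de Rham above $p$ by Lemma \ref{lem:liu}. In case (1), almost all $b_n$ are unramified outside $S$. There are only finitely many such cocycles, and (1) follows.

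For (2), we use that the local invariants of $b_n\cup a^*$ have sum zero. The places above $S$ contribute nothing, by fact (a). The place $v_j$ contributes $\langle b_n(\sigma_j),a^*(\Phi_j)\rangle$ up to a universal sign, and $\bar v_j$ contributes the same amount. Finally, $a^*(\Phi_j)\to a^*(\tau_j)$ by \eqref{eq:frob}.
\end{proof}

\subsection{The leading term of the Fitting ideal}

\begin{prop}\label{prop:D}
There is $D\in\Fitt_R(\XX)$ which has no terms of degree $<2s$ in $(t,y)$, and one of whose coefficients in degree $2s$ lies in $x^{4r-2s}\VV^\times$.
\end{prop}

\begin{proof}
\emph{A square system of relations.} Choose a projection $\mathrm{pr}:\mathcal H\to H$ which respects the signs. Lift it to elements $a^\pm\in H_\pm\otimes\XX_\pm$. Write $\mathbf b(\sigma_j)=\xi_j^++\xi_j^-$ with $\xi_j^\pm\in V\otimes\XX_\pm$.

By Lemma \ref{lem:limit} (1) and fact (a), the kernel of $b\mapsto(b(\sigma_j))_j$ on $\mathcal H_\pm$ is $H_\pm$. By Nakayama's lemma, the $s_++s_-+4r$ coordinates of $a^\pm$ and $\xi_j^\pm$ therefore generate $\XX$. Also, on $\mathcal H_\pm$ the difference $b(\Phi_j)-(\mathrm{pr}\,b)(\tau_j)$ is a linear function $\Lambda^\pm_j$ of $(b(\sigma_i))_i$. Modulo $\mathfrak m_R\XX$, we thus have
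\begin{align}
\mathbf b(\Phi_j)^\pm&\equiv a^\pm(\tau_j)+\Lambda_j^\pm(\xi^\pm),\label{eq:phi}\\
\sum_j\langle\xi_j^\pm,a^*(\tau_j)\rangle&\equiv0\qquad(a^*\in H^*_\pm).\label{eq:rec}
\end{align}
We turn these congruences into equalities by adding combinations of the generators with coefficients in $\mathfrak m_R$. By averaging, we do so compatibly with the involution.

In $\Gamma_n$ we have $\Phi_j\sigma_j=\sigma_j^q\Phi_j$, and $1+\sigma_j+\dots+\sigma_j^{q-1}$ acts as $1$ on $\mathbf V$. Therefore
\begin{equation}\label{eq:tame}
(\Phi_j-1)\mathbf b(\sigma_j)=(\sigma_j-1)\mathbf b(\Phi_j).
\end{equation}
On $\mathbf V$ we have $\sigma_j=\exp(y_j)$, where $y_0=t$ and $y_j=y$ for $j\geq1$. By \eqref{eq:frob}, we have $\Phi_j=\exp(xA)\exp(\lambda_j)$, where $\lambda_j\in\VV t+\VV y$, and $\lambda_j\in t+\VV y$ for $j\geq1$.

Substitute \eqref{eq:phi} in \eqref{eq:tame} and separate the two signs. This gives $4r$ relations, and \eqref{eq:rec} gives $s_++s_-$ more. Let $\mathsf N$ be the square matrix of these relations. Then $D=\det\mathsf N$ lies in $\Fitt_R(\XX)$.

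\emph{The order of $D$.} With respect to the signs, $\mathsf N$ has two square diagonal blocks, whose entries are even in $(t,y)$. Its other entries are odd. The Selmer cocycles over $\VV$ defined by $H_\pm$ show that the block of sign $\pm$ has corank at least $s_\pm$ at $t=y=0$.

Suppose that $s=s_+$; the other case is symmetric. After a change of basis over the fraction field of $\VV$, there are $s$ columns of the $+$ block which vanish at the origin, hence vanish to order two. Replace $(t,y)$ by $(Zt,Zy)$, multiply the $-$ rows by $Z$, and divide the $-$ columns by $Z$. All entries remain power series in $Z$, and those $s$ columns become divisible by $Z^2$. So $D$ has order at least $2s$.

\emph{The leading form.} The $4r$ rows which come from \eqref{eq:tame} have entries in the ideal $(x,t,y)$. Hence
\begin{equation}\label{eq:lead}
D\equiv\widetilde D(x,t,y)\bmod\mathfrak M\cdot(x,t,y)^{4r},
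\end{equation}
where $\widetilde D\in E[X,t,y]$ is homogeneous of degree $4r$. It is the determinant of the system formed by \eqref{eq:rec} and
\[
XA\xi_j^\pm+\bar\lambda_j\xi_j^\mp-y_j\Lambda_j^\mp(\xi^\mp)=y_ja^\mp(\tau_j),
\]
where $\bar\lambda_j\in Et+Ey$ is the reduction of $\lambda_j$.

Put $X=1$ and let $J$ interchange the signs. Since $\tau_0=1$, the system reads $\mathsf R\xi=0$ and $\mathsf M\xi=yJ\mathsf Ca$. Here $\mathsf Ca=(a^\pm(\tau_j))_j$, the map $\mathsf R$ does not involve $\xi_0$, and $\mathsf M$ is invertible at $t=y=0$. Thus
\[
\widetilde D(1,t,y)=\pm y^{s_++s_-}\det\mathsf M\cdot\det(\mathsf R\mathsf M^{-1}J\mathsf C).
\]
At $y=0$, the rows of $\mathsf M$ with $j\geq1$ are $(A+tJ)\xi_j$, and $(A+tJ)^{-1}J=(AJ-t)/(\kappa-t^2)$. So $\mathsf R\mathsf M^{-1}J\mathsf C$ becomes $\mathsf B_t/(\kappa-t^2)$.

The polynomial $\det\mathsf B_t$ is divisible by $t^{|s_+-s_-|}$, because $\mathsf B_0$ has rank at most $2\min(s_+,s_-)$. By Lemma \ref{lem:tau}, the monomial $y^{s_++s_-}t^{|s_+-s_-|}$ therefore occurs in $\widetilde D(1,t,y)$. It has degree $2s$, and by \eqref{eq:lead} its coefficient in $D$ lies in $x^{4r-2s}\VV^\times$.
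\end{proof}

\section{An upper bound for congruences}

\subsection{Ribet's method}
Consider the reduced $\OO[\Delta_n]$-algebra generated by the unramified Hecke operators at split places on $\cS(U_1(n))$. The representations $\pi(\delta\chi_n)$ define a homomorphism $\lambda_n$ from this algebra to $\OO[\Delta_n]$. Let $\mathfrak T_n$ be the local factor through which $\lambda_n$ factors. Its points are given by pairs $(\pi',\delta)$. We write $\lambda$ for $\prod\lambda_n$ followed by \eqref{eq:taylor}.

\begin{prop}\label{prop:ribet}
There is $h=(h_n)\in\prod\mathfrak T_n$ with the following properties.
\begin{enumerate}
\item $h_n$ kills every automorphic representation other than the $\pi(\delta\chi_n)$ with $\delta$ generic.
\item $\lambda(h)$ is the product of $D$, a monomial in $t,y$ and a unit of $\VV[[t,y]]$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a generalized matrix algebra.} Let $\rho$ be the product of the representations $\rho_{\pi'}\otimes(\delta\chi_n)^{-1}$ over the points of $\mathfrak T_n$. It factors through $\Gamma_n$, and its characteristic polynomials have coefficients in $\mathfrak T_n$. Let $\mathcal R_n$ be the $\mathfrak T_n$-algebra generated by its image. The number of generators of $\Gamma_n$ is bounded, and every word in them is integral of degree $d$. By Shirshov's height theorem \cite{DF}, $\mathcal R_n$ is spanned over $\mathfrak T_n$ by a bounded number of group elements.

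Below, $\sigma$ runs through the $\sigma_j$ and $\bar\sigma_j$. Lemma \ref{lem:local} (1) and conjugate self-duality give
\begin{equation}\label{eq:quad}
(\sigma-1)(\sigma-\chi^{-1}(\sigma))=0\quad\text{in }\mathcal R_n .
\end{equation}
Put $\omega=\prod_\sigma(1-\chi^{-1}(\sigma))$. Its image in $\VV[[t,y]]$ is a monomial times a unit.

Fix $\gamma_0\in G_K$ with $d$ distinct eigenvalues on $V\oplus[m]$, all in $E$. Let $\mathfrak T_n'=\mathfrak T_n[z_0,\dots,z_{m+1}]$ be the splitting algebra of the characteristic polynomial of $\rho(\gamma_0)$. It is free of rank $d!$ over $\mathfrak T_n$. Extend $\lambda_n$ to it by sending $z_i$ to the eigenvalue on $E(-i)$ for $i<m$, and $z_m,z_{m+1}$ to the eigenvalues on $V\otimes\chi_n^{-1}$.

Let $\mathbf T$ and $\mathbf R$ be the localizations of $\prod\mathfrak T'_n$ and $\prod(\mathcal R_n\otimes_{\mathfrak T_n}\mathfrak T'_n)$ at the prime $\mathfrak p=\lambda^{-1}(\mathfrak M)$. Then $\mathbf R$ is a finitely generated $\mathbf T$-module, and $\lambda:\mathbf T\to R$ is surjective. Let $I$ be its kernel. The $\pi(\delta\chi_n)$ give a representation of $\mathbf R$ on $\mathbf V\oplus R\oplus\dots\oplus R(1-m)$, with trace $\lambda\circ\tr$.

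The $z_i-z_j$ are units of $\mathbf T$, so $\gamma_0$ has eigenprojectors $\epsilon_0,\dots,\epsilon_{m+1}\in\mathbf R$. Put $\cA_{ij}=\epsilon_i\mathbf R\epsilon_j$. The projectors have rank one, so the trace identifies $\cA_{ii}$ with $\mathbf T$. Computing traces modulo $I$, we find:
\begin{itemize}
\item $\cA_{m,m+1}\cA_{m+1,m}=\mathbf T$, since $V$ is absolutely irreducible;
\item $\cA_{ij}\cA_{ji}\subset I$ for every other pair $\{i,j\}$ of distinct indices.
\end{itemize}

\emph{Step 2: killing the column of index $0$.} For $1\leq i\leq m$, put
\[
B_i=\cA_{i0}\Big/\Bigl(I\cA_{i0}+\sum_{1\leq j\leq m,\ j\neq i}\cA_{ij}\cA_{j0}\Bigr).
\]
Divide $\mathbf R\epsilon_0$ by $I\mathbf R\epsilon_0$ and by the $\mathbf R\cA_{j0}$ for the same indices $j$. As in \cite[\S1.5]{BC}, the quotient is an extension of $R$ by $B_i(-i)$ if $i<m$, and by $\mathbf V\otimes_RB_m$ if $i=m$. The action on $\epsilon_0$ defines a $\bL$-linear map $b_i$ from $\mathbf I$ to this submodule. It kills $\gamma_0-1$ and the $\mathfrak j_u$, and the coordinates of its values generate $B_i$.

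Subtract a coboundary from $b_m$ so that it vanishes at $\gamma$. The coordinates of its values still generate $B_m$, because $\gamma_0-1$ is invertible on $\mathbf V$. So $\XX$ maps onto $B_m$, and $D\in\Fitt_R(B_m)$.

Let $1\leq i<m$. By Lemma \ref{lem:limit} (1) and fact (c), an $R$-linear map $B_i\to E$ which kills all $b_i(\sigma)$ sends $b_i$ to a coboundary. This coboundary vanishes at $\gamma_0$, so it is zero. Hence the $b_i(\sigma)$ generate $B_i$, and \eqref{eq:quad} gives $\omega B_i=0$. We iterate this inclusion $m$ times. A product of the $\cA_{jl}$ along a path which leaves an index $<m$ and returns to it is divisible by $I$. We obtain
\begin{equation}\label{eq:paths}
\omega^m\cA_{i0}\subset I\cA_{i0}+\cA_{im}\cA_{m0},\qquad\text{hence}\qquad\omega^m\cA_{mi}\cA_{i0}\subset I\cA_{m0}.
\end{equation}

By the second inclusion, the finitely generated kernel of $\cA_{m0}/I\cA_{m0}\to B_m$ is killed by $\omega^m$. Fitting ideals commute with base change. So some element of $\Fitt_{\mathbf T}(\cA_{m0})$ maps to $D$ times a power of $\omega$. It kills $\cA_{m0}$ and $\cA_{m+1,0}$. By the first inclusion, some element of $\Fitt_{\mathbf T}(\cA_{i0}/\cA_{im}\cA_{m0})$ maps to a power of $\omega$. The product $h'$ of all these elements satisfies
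\begin{equation}\label{eq:kill}
h'(1-\epsilon_0)\mathbf R\epsilon_0=0,\qquad\lambda(h')=\omega^ND\quad\text{for some }N.
\end{equation}

\emph{Step 3: removing the other reducible points.} Multiply $h'$ by $\prod_\sigma(\tr(\epsilon_0\sigma)-\chi^{-1}(\sigma))$, whose image under $\lambda$ is $\omega$. All further factors will lie outside $\mathfrak p$. We first multiply by the $z_i-z_j$ and clear denominators, so that $h'\in\prod\mathfrak T'_n$ and the finitely many identities in \eqref{eq:kill} hold for every $n$.

Consider a point of $\mathfrak T'_n$, above $(\pi',\delta)$, at which $h'$ does not vanish. There the image of $\epsilon_0$ is a Galois stable line. Its character $\eta$ satisfies $\eta(\sigma)\neq(\delta\chi_n)^{-1}(\sigma)$. By \eqref{eq:quad}, $\eta$ is unramified outside $S$ and $\delta$ is generic. The conductor and the Hodge--Tate weights of $\eta$ are bounded. So $\eta$ lies in a finite set independent of $n$. For each $\eta\neq1$ in this set, choose $g$ with $\eta(g)\neq1$ and multiply $h'$ by $\tr(\epsilon_0g)-\eta(g)$, clearing denominators again. Now only $\eta=1$ survives.

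Thus $\delta\chi_n$, which has weight $0$, occurs in one of the summands $\rho_i\otimes[m_i]$ of Proposition \ref{prop:galois}. Purity forces $m_i\geq m$. So $d_i\leq3$, and irreducibility gives $d_i=1$. It follows that
\[
\rho_{\pi'}=V'\oplus\delta\chi_n\otimes[m],
\]
where $V'$ comes from a cuspidal representation of $GL_2(\mathbf A_K)$ or from two algebraic Hecke characters. By Lemma \ref{lem:local} (1), $V'$ is unramified outside $S$. Its conductor and weights are bounded, so it also lies in a finite set independent of $n$. For each $V'\neq V$ in this set, choose $g$ with $\tr V'(g)\neq\tr V(g)$ and multiply $h'$ by
\[
\chi(g)\bigl(\tr\rho(g)-\tr[m](g)\bigr)-\tr V'(g).
\]
Now only $\pi'=\pi(\delta\chi_n)$ survives.

Finally, multiply $h'$ by $\prod_{i\neq j}(z_i-\lambda_n(z_j))$. This removes all orderings of the roots except the one given by $\lambda_n$. The trace $h_n$ of $h'_n$ from $\mathfrak T'_n$ to $\mathfrak T_n$ then satisfies (1), and $\lambda_n(h_n)=\lambda_n(h'_n)$. This gives (2).
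\end{proof}

\subsection{Proof of Theorem \ref{thm:BK}}
Put $Z_n=h_ne_S$. Evaluating at each character of $\Delta_n$, we deduce from Propositions \ref{prop:ihara} (1) and \ref{prop:ribet} (1) that
\begin{equation}\label{eq:Z}
T_nZ_n=Z_nT_n=\alpha_nZ_n,\qquad\tr_{E[\Delta_n]}Z_n=\lambda_n(h_n).
\end{equation}

By the choice of $U$, the unit ball of $\cS(U_1(n))$ is free over $\OO[\Delta_n]$, and its module of coinvariants is the unit ball of $\cS(U_0(n))$. Let $\mathcal M$ be the ring of bounded sequences of endomorphisms of $\cS(U_0(n))$, modulo those of negligible norm. It is a torsion-free $\VV$-algebra, with a trace to $\VV$. Choose bases and apply \eqref{eq:taylor} to the matrix entries. Then $(Z_n)$ and $(T_n)$ become elements of $\mathcal M[[t,y]]$.

Write $Z=\sum Z_{ij}t^iy^j$. Its trace is $\lambda(h)\neq0$. By Proposition \ref{prop:ihara} (2), the constant term of $T$ is $T^0=(\alpha_n^0e_n)$, and $\alpha^0=(\alpha_n^0)$ is non-zero in $\VV$.

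Let $N$ be the lowest degree which occurs in $Z$, and let $i+j=N$. By \eqref{eq:Z}, we have $T^0Z_{ij}=Z_{ij}T^0=\alpha^0Z_{ij}$. Since $T^0$ has rank one,
\[
(\alpha^0)^2Z_{ij}=T^0Z_{ij}T^0=\alpha^0\tr(Z_{ij})\,T^0 .
\]
So $\tr Z_{ij}\neq0$ whenever $Z_{ij}\neq0$, and $N$ is also the lowest degree which occurs in $\lambda(h)$. Moreover, $\tr(Z_{ij})e_n$ is bounded for almost all $n$. By Proposition \ref{prop:ihara} (3), every coefficient of $\lambda(h)$ in degree $N$ lies in $x^{4r}\VV$.

By Propositions \ref{prop:D} and \ref{prop:ribet} (2), one of these coefficients lies in $x^{4r-2s}\VV^\times$. This contradicts $s>0$. \qed

\section{Application to two-variable Iwasawa theory}

We may enlarge $L$. So we assume that $L$ is a CM field which contains $\mu_p$ and the field cut out by the prime-to-$p$ part of the nebentypus.

\subsection{The case of a cuspform}

\begin{proof}[Proof of Theorem 1]
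(1) The compatible system of $f$ remains irreducible over the maximal totally real subfield $L^+$. By \cite[Theorem 5.4.1]{BLGGT}, it becomes automorphic over a totally real extension $F/L^+$. For $j<k/2$, apply Theorem \ref{thm:BK} with $m=k-2j$ to $V_f(j)$ and to its twist by the character of $LF/F$. This gives the vanishing over $LF$, hence over $L$. For $j>k/2$, use $V_f(j)\cong V_{\bar f}(k-j)^*(1)$.

(2) Fix $j$ with $1\leq j<k/2$, taking $j=(k-1)/2$ if $k$ is odd. By (1) and fact (a), $V_f(k-j)$ has no non-zero locally trivial classes and no local invariants at finite places. Poitou--Tate duality gives
\begin{equation}\label{eq:H2}
H^2(L_\Sigma/L,V_{\bar f}(j))=0 .
\end{equation}
As $\mu_p\subset L$, the representation $V_{\bar f}(j)$ of $G_L$ is a specialization of $(T\widehat\otimes\Lambda_\cyc^\sharp)^*(1)$ on every local component. The formation of $H^2$ commutes with specialization, because the cohomological dimension is two. So $\mathbf H^2(L,T)$ vanishes at one prime of each component, and it is torsion.

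(3) Let $\mathbf A$ be the discrete cyclotomic deformation of $A$ over $\Lambda_L$. By Shapiro's lemma, the Selmer group is contained in the kernel $\mathcal K(\mathbf A)$ of
\[
H^1(L_\Sigma/L,\mathbf A)\longrightarrow\prod_{u\mid p}H^1(I_u,\mathbf A/F^+\mathbf A).
\]
Let $\mathfrak P$ be the prime which corresponds to $V=V_f(j)$, with $j$ as in (2). We have $H^0(L,V)=0$. We also have $H^0(I_u,V/F^+V)=0$, since $V/F^+V$ has non-zero Hodge--Tate weight. So the duals of the corresponding groups $H^0$ for $\mathbf A$ vanish at $\mathfrak P$. Hence $\mathcal K(\mathbf A[\mathfrak P])\to\mathcal K(\mathbf A)[\mathfrak P]$ has finite kernel and cokernel.

The corank of the source is $\dim\mathcal K(V)$. A class in $\mathcal K(V)$ comes locally from $H^1(L_u,F^+V)$, so it is de Rham. By fact (a), it lies in $H^1_f(L,V)=0$. Thus $\mathcal K(\mathbf A)^\vee$ vanishes at $\mathfrak P$, and it is torsion.
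\end{proof}

\subsection{The case of a family}

\begin{proof}[Proof of Theorems 2 and 3]
We first find a classical member of odd weight. For a Hida family this is immediate. The disc of a Coleman family contains the weight $z\mapsto\omega_p(z)^{k_0-k}z^k$ whenever $k$ is $p$-adically close to $k_0$, where $\omega_p$ is the Teichm\"uller character. Since $p$ is odd, $k$ may be taken odd and large. By Coleman's classicality theorem \cite{Co}, the specialization is then a cuspform of weight $k$.

Only finitely many of these cuspforms have complex multiplication. Indeed, only finitely many quadratic fields can occur, and for each of them $A_\ell(\mathbb F)\neq0$ for some inert prime $\ell$. Choose a member $f$ of odd weight $k\geq3$ without complex multiplication, and put $j=(k-1)/2$, so that $m=1$.

By \eqref{eq:H2}, $\mathbf H^2(L,\mathbb T)$ vanishes at one prime of each local component of $\mathbb I\widehat\otimes\Lambda_\cyc$. So it is torsion. The global Euler characteristic formula then gives the rank of $\mathbf H^1(L,\mathbb T)$. This proves Theorem 3 (1).

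In the ordinary case, $\mathbb T$ and its filtration are free at arithmetic primes. The proof of Theorem 1 (3) applies to the prime of $\mathbb I\widehat\otimes\Lambda_L$ defined by $(f,j)$. This proves Theorem 2 (1).

Finally, a non-zero element of $\mathbb I[[X]]$ has non-zero specialization at all but finitely many height one primes of $\mathbb I$. Apply this to an annihilator of the torsion module. Base change for $H^2$ gives Theorem 3 (2). For Theorem 2 (2), choose on each of the remaining arithmetic fibres a point at which the annihilator is non-zero and the groups $H^0$ above vanish. The comparison of Selmer groups in the proof of Theorem 1 (3) applies at that point, and it shows that the dual Selmer group of the fibre is torsion.
\end{proof}

\end{document}
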